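\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\EE}{\mathbb E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\sph}{\mathbb S^{n-1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ld}{\lambda}
\newcommand{\va}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Discretization on Grassmann manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(n,k)$ be the manifold of $k$-dimensional subspaces of $\R^n$, let $[E,W]$ be the factor by which orthogonal projection onto $E$ multiplies $k$-volume in $W$, and let $m=\max\{k,n-k\}$. We prove that for each $N\ge2$ there exist $E_1,\dots,E_N\in G(n,k)$ and $a_1,\dots,a_N\ge0$ such that for all $W\in G(n,k)$,
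\[
\Bigl|1-\sum_{i=1}^Na_i[E_i,W]\Bigr|\le CN^{-\frac12-\frac3{2m}}(\log N)^{3m+1},
\]
and that the power of $N$ cannot be improved. This determines the optimal exponent for discretizing the Cauchy--Crofton formula in every dimension and codimension. We also find the optimal exponent for approximating the Euclidean ball by Minkowski sums of $k$-dimensional balls, and we show that Kubota's formula can be discretized with error $o(N^{-1/2})$, uniformly over convex bodies, if and only if $n-k\le3$. The general theory of discretization on metric spaces gives the displayed exponent with the dimension $k(n-k)$ in place of $m$. The gain comes from lattices in cyclic division algebras.
\end{abstract}

\maketitle

\section{Introduction}

This article is about replacing the averages of integral geometry by finite sums. The formulae of Cauchy, Crofton and Kubota express the $k$-dimensional size of a set in $\R^n$ as the mean size of its projections onto $k$-dimensional subspaces. Only finitely many projections can be measured, so one wants to know how well $N$ of them can do. Betke and McMullen \cite{BM} raised this question for the intrinsic volumes of convex bodies.

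For lengths of curves and areas of hypersurfaces, the question is that of approximating a ball by zonotopes, and the optimal error has order $N^{-\frac12-\frac3{2(n-1)}}$. The lower bound is due to Bourgain, Lindenstrauss and Milman \cite{BLM}. Bourgain and Lindenstrauss \cite{BL} matched it up to a factor $\sqrt{\log N}$, which was removed by Matou\v sek \cite{Ma} for $n\ge5$ and by Siegel \cite{Si} in general.

Buhmann, Dai and Niu \cite{BDN} carried the method of \cite{BL} over to compact metric spaces of dimension $\beta$, with error $N^{-\frac12-\frac3{2\beta}}\sqrt{\log N}$. Their theorem applies to the oriented Grassmannian in its Pl\"ucker embedding, with $\beta=k(n-k)$. The same dimension governs quasi-Monte Carlo integration on Grassmannians \cite{BEG}. For $2\le k\le n-2$ we know of no better published exponent.

Our goal is to show that the best possible error $\va_N$ in a formula
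\[
\Bigl|1-\sum_{i=1}^Na_i[E_i,W]\Bigr|\le\va_N,\qquad W\in G(n,k),
\]
satisfies
\[
cN^{-\frac12-\frac3{2m}}\le\va_N\le CN^{-\frac12-\frac3{2m}}(\log N)^{3m+1},\qquad m=\max\{k,n-k\}.
\]
Thus, up to logarithms, $k$-dimensional surfaces can be measured as accurately in $\R^{2k}$ as in $\R^{k+1}$, although the two Grassmannians have dimensions $k^2$ and $k$. Monte Carlo sampling gives only $N^{-1/2}$. Our constants depend on $n$.

Section~2 collects the known results that we use. In Section~3 we show that, in matrix coordinates on $G(n,k)$, our integrands have Fourier transforms supported on the matrices of rank at most one. This is a form of John's equations \cite{Jo}, and it reflects the small range of the cosine transform determined by Alesker and Bernstein \cite{AB}.

Section~4 contains the main new step, Theorem~\ref{thin}. A regular partition of $G(n,k)$ into cells of diameter $1/\ld$ needs about $\ld^{k(n-k)}$ cells. We show that, for our integrands, the invariant measure can be replaced by a measure living on only $\ld^m$ such cells, up to logarithms. They are centred on a lattice whose dual stays away from the matrices of rank one. This is a noncommutative analogue of Frolov's cubature \cite{Fr}.

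Section~5 proves the estimate above as Theorem~\ref{crofton}. Section~6 treats intrinsic volumes of arbitrary convex bodies. There the Monte Carlo order can be beaten exactly when $n-k\le3$, but our two bounds on the exponent do not meet when $k>n-k\in\{2,3\}$. Section~7 determines the exponent for Minkowski sums of $k$-dimensional balls, and Section~8 gives examples.

\section{Preliminaries}

Throughout, $n\ge3$, $1\le k\le n-1$,
\[
q=n-k,\qquad m=\max\{k,q\}.
\]
Constants $c,C>0$ depend only on $n$ and on auxiliary functions that are fixed once and for all. We write $\sigma$ for the invariant probability measure on $G(n,k)$, $\mathrm dv$ for that on a sphere, and $P_E$ for the orthogonal projection onto $E$. For $Y\in C(\sph)$, the mean of $Y$ over $E\cap\sph$ is denoted by $RY(E)$. Matrices carry the Frobenius norm.

First, we need two probabilistic facts. The following one goes back to \cite{BL}.

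\begin{thm}[{\cite[Theorem 3.1]{BDN}}]\label{local}
Let $\mu$ be a finite positive Borel measure on a compact metric space $Q$, and let $V\subset C(Q)$ be a finite-dimensional subspace. There is a random positive measure $\nu$ on $Q$, with at most $\dim V+2$ atoms and the same mass as $\mu$, such that $\int f\dd\nu=\int f\dd\mu$ for all $f\in V$, and $\EE\int f\dd\nu=\int f\dd\mu$ for all $f\in C(Q)$.
\end{thm}

By Bernstein's inequality, independent centred random variables $h_j$ with
\begin{equation}\label{bern}
|h_j|\le\va,\qquad\sum_j\EE h_j^2\le\va^2
\end{equation}
satisfy $\operatorname{Prob}\{|\sum_jh_j|>x\va\}\le2e^{-x/3}$ for $x\ge1$.

Second, we record some classical multipliers. For $E\in G(n,k)$, put $E'=E$ if $k\le q$ and $E'=E^\perp$ otherwise, so that $E'$ has codimension $m$.

\begin{lem}\label{mult}
There are numbers $\tau_\ell$, $\ell=0,2,4,\dots$, with $|\tau_\ell|\asymp(1+\ell)^{-(m+k+2)/2}$, such that for every $E\in G(n,k)$ and every spherical harmonic $Y$ of even degree $\ell$,
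\[
\int_{\sph}|P_Ev|\,Y(v)\dd v=\tau_\ell\,RY(E').
\]
\end{lem}

\begin{proof}
We have
\begin{equation}\label{norm}
|P_Ev|=c_k\,R\bigl(|\langle\cdot,v\rangle|\bigr)(E).
\end{equation}
The kernel $|\langle u,v\rangle|$ acts on harmonics of even degree $\ell$ by a multiplier of modulus $\asymp(1+\ell)^{-(n+2)/2}$ \cite[Section 3.4]{Gr}. This settles the case $k\le q$.

The average of $Y$ over $O(E)\times O(E^\perp)$ is a multiple of the Jacobi polynomial $P_{\ell/2}^{(k/2-1,\,q/2-1)}(1-2|P_Ev|^2)$. Its values at $\mp1$ give $RY(E)=b_\ell RY(E^\perp)$ with $|b_\ell|\asymp(1+\ell)^{(q-k)/2}$. This settles the other case.
\end{proof}

Third, we use the following facts from \cite[Chapters 2, 5 and 7]{Sc}. A convex body is a nonempty compact convex set. Mixed volumes are continuous and monotone, and smooth bodies of positive curvature are dense. Kubota's formula says that the intrinsic volume $V_k(K)$ is a constant multiple of $\int\vol_k(P_EK)\dd\sigma(E)$. With $B^n$ the unit ball and positive constants $c',c''$,
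\begin{equation}\label{mixed}
V_k(K)=c'\,V(K[k],B^n[q]),\qquad\vol_k(P_EK)=c''\,V\bigl(K[k],(B^n\cap E^\perp)[q]\bigr).
\end{equation}
For smooth bodies of positive curvature, $V(K[k],Q[q])$ is a constant multiple of
\begin{equation}\label{disc}
\int_{\sph}h_Q\,D\bigl(\nabla^2h_K[k],\nabla^2h_Q[q-1]\bigr)\dd v.
\end{equation}
Here $h_K$ is the support function, and $D$ is the mixed discriminant of the Hessians restricted to $v^\perp$. Also, $V_k(K)/V_k(B^n)\le(V_1(K)/V_1(B^n))^k$.

Finally, we fix coordinates. For $A\in\MM:=\R^{k\times q}$, let
\[
E_A=\{(u,A^Tu):u\in\R^k\},\qquad T_A=(I_k\ \ A),\qquad J(A)=\det(I_k+AA^T)^{1/2}.
\]
The map $T_A:\R^n\to\R^k$ has kernel $E_A^\perp$ and multiplies volume on $E_A$ by $J(A)$.

By a \emph{Gevrey function} we mean a compactly supported function $w$ with $|\partial^\alpha w|\le C^{|\alpha|+1}(\alpha!)^2$ for all $\alpha$. This class contains cut-off functions and partitions of unity, and it is preserved by real-analytic factors and changes of variables. Its members satisfy
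\begin{equation}\label{gev}
|\partial^\alpha\widehat w(\eta)|\le C_\alpha e^{-c_\alpha\sqrt{|\eta|}},\qquad\text{where }\widehat w(\eta)=\int w(X)e^{-2\pi i\langle\eta,X\rangle}\dd X;
\end{equation}
see \cite[Chapter 1]{Ro}. Hence there are finitely many rotations $O_i$ and Gevrey functions $w_i\ge0$, supported in $\{|A|\le1\}$, such that
\begin{equation}\label{charts}
\int h\dd\sigma=\sum_i\int_\MM h(O_iE_A)\,w_i(A)\dd A,\qquad h\in C(G(n,k)).
\end{equation}
Each of our families of integrands is rotation invariant. It therefore suffices to discretize one measure $w(A)\dd A$, with $w=w_i$, and then add the rotated formulae.

\section{A preliminary result}

\begin{defn}
Let $\JJ$ be the space of continuous functions of polynomial growth on $\MM$ whose distributional Fourier transforms are supported on the matrices of rank at most one. We write $\|f\|_*=\sup_A(1+|A|)^{-n}|f(A)|$.
\end{defn}

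The space $\JJ$ is closed under translations and under multiplication by polynomials. It is also closed under pointwise limits and integrals over a parameter, provided there is a common polynomial bound and the result is continuous.

\begin{thm}\label{john}
The following functions of $A$ belong to $\JJ$:
\begin{enumerate}[\rm(i)]
\item $g(A^Tx)$ and $g(Ay)$, for fixed vectors $x,y$ and continuous $g$ of polynomial growth;
\item $J(A)^{-1}RY(E_A)$, for $Y\in C(\sph)$;
\item $f_K(A):=J(A)\vol_k(P_{E_A}K)$, for a convex body $K$.
\end{enumerate}
The function in {\rm(ii)} is bounded by $\|Y\|_\infty$, and $\|f_K\|_*\le CV_k(K)$.
\end{thm}

\begin{proof}
(i) The function $g(A^Tx)$ is invariant under translation by the subspace $\{Z:Z^Tx=0\}$. So its Fourier transform is supported on the orthogonal complement $\{x\xi^T:\xi\in\R^q\}$. The other case is the transpose of this one.

(ii) Extend $Y$ homogeneously of degree $-k$. A linear change of variables gives
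\[
J(A)^{-1}RY(E_A)=\int_{\mathbb S^{k-1}}Y(u,A^Tu)\dd u,
\]
and (i) applies to the integrand.

(iii) The bound follows from \eqref{mixed}, monotonicity and $J(A)\le(1+|A|)^k$. By approximation, we may assume that $K$ is smooth with positive curvature. We have $f_K(A)=\vol_k(T_AK)$, and $T_AK$ has support function $u\mapsto h_K(u,A^Tu)$. Thus $f_K(A)$ is a constant multiple of
\[
\int_{\mathbb S^{k-1}}h_K(u,A^Tu)\,e_{k-1}\bigl(T_A\nabla^2h_K(u,A^Tu)T_A^T\bigr)\dd u,
\]
where $e_{k-1}$ is the sum of the principal minors of order $k-1$. The Hessian of $h_K$ is bounded outside the unit ball. So for each $u$ the integrand is a sum of polynomials in $A$ multiplied by functions of type (i), with bounds uniform in $u$.
\end{proof}

\section{Thin decompositions of the invariant measure}

From now on $\ld$ is sufficiently large, and
\[
M=\ld^m(\log\ld)^{2m^2},\qquad\text{so that}\quad\ld^m\le M\le\ld^n.
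\]

\begin{thm}\label{thin}
Let $w\ge0$ be a Gevrey function supported in $\{|A|\le1\}$. There are at most $CM$ closed balls $B_j\subset\{|A|\le4\}$ of radius $1/\ld$, and positive measures $\mu_j$ on $B_j$ of mass at most $C/M$, with the following properties. If $\mu=\sum_j\mu_j$ and $f\in\JJ$, then
\begin{equation}\label{exact}
\Bigl|\int J^\iota f\dd\mu-\int J^\iota fw\dd A\Bigr|\le C\ld^{-10n}\|f\|_*,\qquad\iota\in\{-1,0,1\}.
\end{equation}
If moreover $f\ge0$, then
\begin{equation}\label{count}
\frac1M\sum_j\min_{B_j}f\le C\int_{|A|\le5}f\dd A+C\ld^{-10n}\|f\|_*.
\end{equation}
\end{thm}

The proof uses the natural order of a cyclic division algebra. The construction is classical, and the same determinant property underlies the space-time codes of \cite{ORBV}. We include the argument.

\begin{lem}\label{lattice}
There is a lattice $\Gamma$ of full rank in $\R^{m\times m}$ such that $|\det\eta|\ge1$ for every nonzero $\eta\in\Gamma$.
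\end{lem}

\begin{proof}
By Dirichlet's theorem, choose a prime $\ell\equiv1\pmod{2m}$ and a prime $p$ that is a primitive root modulo $\ell$. The subfield of degree $m$ of the $\ell$-th cyclotomic field is real and cyclic, and $p$ remains prime in its ring of integers $\mathcal O$. Let $\gamma$ generate its Galois group.

Put $D(x)=\operatorname{diag}(x,\gamma x,\dots,\gamma^{m-1}x)$. Let $\Pi$ have ones on the superdiagonal, $p$ in the lower left corner, and zeros elsewhere. Then $\Pi^m=pI$ and $\Pi D(x)\Pi^{-1}=D(\gamma x)$. Let $\Gamma$ consist of the matrices
\[
\eta(x_0,\dots,x_{m-1})=\sum_{j=0}^{m-1}D(x_j)\Pi^j,\qquad x_j\in\mathcal O.
\]
The $j$-th cyclic diagonal of this matrix is the Minkowski embedding of $x_j$, up to factors $p$. So $\Gamma$ is a lattice of full rank. Applying $\gamma$ to the entries of $\eta$ gives $\Pi\eta\Pi^{-1}$. Hence $\det\eta$ is a Galois-invariant algebraic integer, that is, $\det\eta\in\mathbb Z$.

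It remains to show that $\det\eta\ne0$ when $\eta\neq0$. Modulo $p\mathcal O$, the matrix $\eta$ is triangular with diagonal $D(x_0)$. So $\det\eta\ne0$ if $x_0\notin p\mathcal O$. If $x_0\in p\mathcal O$, then
\[
\eta(x_0,\dots,x_{m-1})=\eta(x_1,\dots,x_{m-1},x_0/p)\,\Pi .
\]
Repeating this step $m$ times divides every $x_j$ by $p$. So a nonzero $\eta$ reaches the first case after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
We work in $\R^{m\times m}$. Let $\mathcal C$ be its cone of matrices of rank at most one, and let $A(X)$ be the upper left $k\times q$ block of $X$. For $f\in\JJ$ put $F(X)=f(A(X))$. Then $\widehat F$ is supported in $\mathcal C$. We may assume $\|f\|_*=1$.

With a large constant $C_0$, set
\[
L=(C_0\log\ld)^2,\qquad t=(2\ld)^{1/m}L.
\]
We claim that
\begin{equation}\label{avoid}
\eta\in t\Gamma,\quad0<|\eta|\le L\ld\quad\Longrightarrow\quad\dist(\eta,\mathcal C)>L.
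\end{equation}
Otherwise all singular values of $\eta$ but the largest are at most $L$. Then $|\det\eta|\le\ld L^m<t^m$, contrary to Lemma~\ref{lattice}.

Let $\Lambda$ be the lattice dual to $t\Gamma$. Its density $M_0$ is a constant multiple of $t^{m^2}$, so $M_0\asymp M$. Fix a Gevrey function $\psi\ge0$ with integral one, supported in the unit ball, and put $\psi_\ld=\ld^{m^2}\psi(\ld\,\cdot)$. By Poisson summation,
\[
\Theta(X):=\frac1{M_0}\sum_{Z\in\Lambda}\psi_\ld(X-Z)=\sum_{\eta\in t\Gamma}\widehat\psi(\eta/\ld)e^{2\pi i\langle\eta,X\rangle}.
\]
We next show that for any fixed Gevrey function $\omega$, and $C_0$ large enough,
\begin{equation}\label{key}
\Bigl|\int F\omega\,(\Theta-1)\dd X\Bigr|\le C\ld^{-10n}.
\end{equation}
The integral equals $\sum_{\eta\ne0}\widehat\psi(\eta/\ld)I(\eta)$, where $I(\eta)=\int F\omega e^{2\pi i\langle\eta,X\rangle}\dd X$. Since $|I(\eta)|\le C$ and $t\ge1$, \eqref{gev} shows that the terms with $|\eta|>L\ld$ contribute at most $C\ld^{m^2}e^{-c\sqrt L}$.

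For the other terms, write $\omega=\omega_0+\omega_1$ with $\widehat\omega_0=\chi(\cdot/L)\widehat\omega$. Here $\chi$ is smooth, supported in the unit ball, and equal to one on the ball of radius $\frac12$. The Schwartz function $\omega_0e^{2\pi i\langle\eta,\cdot\rangle}$ has its spectrum within distance $L$ of $\eta$. By \eqref{avoid}, its integral against $F$ vanishes. By \eqref{gev}, the derivatives of $\widehat\omega_1$ up to any fixed order have $L^1$ norm at most $Ce^{-c\sqrt L}$. Hence
\[
|\omega_1(X)|\le Ce^{-c\sqrt L}(1+|X|)^{-n-m^2-1},\qquad\text{and so}\quad|I(\eta)|\le Ce^{-c\sqrt L}.
\]
There are at most $C(L\ld)^{m^2}$ such terms. Since $e^{-c\sqrt L}=\ld^{-cC_0}$ with $c$ independent of $C_0$, this proves \eqref{key}. We shall use it for only four functions $\omega$.

Let $\omega(X)$ be the product of $w(A(X))$ with a Gevrey probability density, supported in the unit ball, in the remaining entries of $X$ (if there are any). Enumerate the points of $\Lambda$ with norm at most $3$ as $Z_j$. There are at most $CM$ of them. Let $B_j$ have centre $A(Z_j)$, and let $\mu_j$ be the image of
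\[
M_0^{-1}\omega(X)\psi_\ld(X-Z_j)\dd X
\]
under $X\mapsto A(X)$. Then $\mu_j$ has the stated support and mass, and $\mu$ is the image of $\omega\Theta\dd X$. So \eqref{exact} is \eqref{key} for the Gevrey functions $J(A(X))^\iota\omega(X)$.

Finally, let $\omega'\ge0$ be a Gevrey function equal to one for $|X|\le4$ and vanishing for $|X|\ge5$. If $f\ge0$, then $M_0^{-1}\sum_j\min_{B_j}f\le\int F\omega'\Theta\dd X$. Now \eqref{key} for $\omega'$ gives \eqref{count}.
\end{proof}

\section{Discretization of Crofton's formula}

For $E,W\in G(n,k)$, let $[E,W]$ be the absolute determinant of $P_E:W\to E$. Equivalently, it is the modulus of the inner product of unit $k$-vectors representing $E$ and $W$. In particular, $[E,W]=[E^\perp,W^\perp]$. Our main result is the following.

\begin{thm}\label{crofton}
For each $N\ge2$ there exist $E_1,\dots,E_N\in G(n,k)$ and $a_1,\dots,a_N\ge0$ such that
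\[
\max_{W\in G(n,k)}\Bigl|1-\sum_{i=1}^Na_i[E_i,W]\Bigr|\le CN^{-\frac12-\frac3{2m}}(\log N)^{3m+1}.
\]
For every choice of $N$ subspaces and real weights, the left side is at least $cN^{-\frac12-\frac3{2m}}$.
\end{thm}

\subsection{Proof of the upper bound in Theorem \ref{crofton}}
We apply the randomization of \cite{BL,BDN} to the measures of Theorem~\ref{thin}. Let $\mathcal P$ be the space of polynomials of degree at most $n$ on $\MM$. Apply Theorem~\ref{local} to each $\mu_j$, independently, with $V=\mathcal P+J^{-1}\mathcal P$. This gives random measures $\nu_j$. We put
\[
\nu=\sum_j\nu_j,\qquad h_j(f)=\int f\dd(\nu_j-\mu_j).
\]
The variables $h_j(f)$ are independent and centred, and $\nu$ and $\mu$ have mass at most $C$.

Over all the charts in \eqref{charts}, these measures have at most $C_1M$ atoms. Given a large $N$, we choose $\ld$ with $C_1M=N$. Then, for fixed $s>0$,
\begin{equation}\label{convert}
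M^{-\frac12}\ld^{-\frac s2}\log\ld\asymp N^{-\frac12-\frac s{2m}}(\log N)^{sm+1}.
\end{equation}
Bounded values of $N$ are covered by taking zero weights and enlarging $C$. The same conventions apply in Sections 6 and 7.

\begin{lem}\label{net}
Let $f_z$ be continuous functions on $\{|A|\le4\}$, indexed by a fixed compact manifold, and $\ld^{2n}$-Lipschitz in $z$ for the uniform norm. Suppose that $\va\ge\ld^{-2n}$ and that the $h_j(f_z)$ satisfy \eqref{bern} for each $z$. Then, with probability at least $\frac34$,
\[
\sup_z\Bigl|\int f_z\dd(\nu-\mu)\Bigr|\le C\va\log\ld.
\]
\end{lem}

\begin{proof}
Take a $\ld^{-4n}$-net with at most $\ld^C$ points. Apply Bernstein's inequality at each of them, with $x$ a large multiple of $\log\ld$. Moving $z$ to the net changes the integral by at most $C\ld^{-2n}$.
\end{proof}

Fix $W$ with orthonormal basis $z_1,\dots,z_k$, and put $p(A)=\det(T_Az_1,\dots,T_Az_k)$. Then
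\[
[E_A,W]=J(A)^{-1}|p(A)|.
\]
We have $|p|=f_K$ for a unit cube $K\subset W$, so $|p|\in\JJ$ and $\|p\|_*\le C$. The polynomial $p$ has bounded coefficients and degree at most $k$. It is affine in each entry of $A$, hence harmonic.

Let $b_j=\max_{B_j}|p|$ if $p$ has a zero in $B_j$, and $b_j=0$ otherwise. In the second case $J^{-1}|p|$ agrees on $B_j$ with a member of $V$. Therefore $h_j:=h_j(J^{-1}|p|)$ satisfies
\begin{equation}\label{bj}
|h_j|\le Cb_j/M,\qquad b_j\le C/\ld.
\end{equation}
We claim that
\begin{equation}\label{sumb}
\sum_jb_j\le CM\ld^{-2}.
\end{equation}

Fix a smooth, compactly supported $\varphi\ge0$ on $\MM$ that is positive for $|Z|\le3$. If $P$ is harmonic, then $|P|$ is subharmonic, so $\int|P|\Delta\varphi\ge0$. Equality forces $|P|$ to be harmonic for $|Z|<3$. If $P$ also has a zero with $|Z|\le2$, the minimum principle then gives $P=0$. By compactness and homogeneity,
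\begin{equation}\label{compact}
\int|P|\Delta\varphi\dd Z\ge c\max_{|Z|\le2}|P(Z)|
\end{equation}
for all harmonic polynomials $P$ of degree at most $k$ having such a zero.

Now consider
\[
g(A)=\int|p(A+Z/\ld)|\,\Delta\varphi(Z)\dd Z.
\]
We have $g\in\JJ$, $g\ge0$ and $\|g\|_*\le C$. By \eqref{compact}, $g\ge cb_j$ on $B_j$. Let $\chi\ge0$ be a smooth cut-off equal to one for $|A|\le5$. Integration by parts gives
\[
\int_{|A|\le5}g\dd A\le\int g\chi\dd A=\ld^{-2}\iint|p(A+Z/\ld)|\,\varphi(Z)\Delta\chi(A)\dd Z\dd A\le C\ld^{-2}.
\]
So \eqref{sumb} follows from \eqref{count}.

By \eqref{bj} and \eqref{sumb}, we have $\sum_j\EE h_j^2\le CM^{-1}\ld^{-3}$ and $|h_j|\le C/(M\ld)$. Thus \eqref{bern} holds with $\va=CM^{-1/2}\ld^{-3/2}$. Since $[E,W]$ is uniformly Lipschitz in $W$, Lemma~\ref{net} and \eqref{exact} provide a realization of $\nu$ with
\[
\max_W\Bigl|\int[E_A,W]\dd\nu-\int[E_A,W]\,w\dd A\Bigr|\le CM^{-\frac12}\ld^{-\frac32}\log\ld.
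\]
Add over the charts, divide by the positive constant $\int[E,W]\dd\sigma(E)$, and use \eqref{convert} with $s=3$. \qed

\subsection{Proof of the lower bound in Theorem \ref{crofton}}
For $k=1$ and positive weights, the next lemma is the lower bound of \cite{BLM}. We need the general case in Section~7.

\begin{lem}\label{lower}
For all $E_1,\dots,E_N\in G(n,k)$ and all real $a_i$,
\[
\va:=\max_{v\in\sph}\Bigl|1-\sum_{i=1}^Na_i|P_{E_i}v|\Bigr|\ge cN^{-\frac12-\frac{k+2}{2m}}.
\]
\end{lem}

\begin{proof}
Let $\kappa=(m+k+2)/2$ and $\delta=cN^{-1/m}$. The subspaces $E_i'$ have codimension $m$. So for small $c$, the set of $v\in\sph$ at distance at least $2\delta$ from all of them has measure at least $\frac12$. Mollify its indicator function with a smooth zonal kernel of radius $\delta$.

The result is an even function $Y$ that vanishes on every $E_i'\cap\sph$, has mean at least $\frac12$, and satisfies $\|\Delta^jY\|_2\le C_j\delta^{-2j}$ for all $j\ge0$. By H\"older's inequality, its harmonic components $Y_\ell$ satisfy $\sum_\ell(1+\ell)^{2\kappa}\|Y_\ell\|_2^2\le C\delta^{-2\kappa}$.

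Put $g=\sum_\ell\tau_\ell^{-1}Y_\ell$. Lemma~\ref{mult} gives $\|g\|_2\le C\delta^{-\kappa}$, $|\int g\dd v|\ge c$, and $\int|P_{E_i}v|g\dd v=RY(E_i')=0$. Hence
\[
c\le\Bigl|\int\Bigl(1-\sum_ia_i|P_{E_i}v|\Bigr)g\dd v\Bigr|\le C\va\delta^{-\kappa}.\qedhere
\]
\end{proof}

By passing to orthogonal complements in Theorem~\ref{crofton}, we may assume $k=m$. Fix a subspace $H$ of dimension $m+1$, and test only the subspaces $W=H\cap v^\perp$ with $v$ a unit vector in $H$. The $k$-vector of $W$ is the Hodge dual of $v$ in $H$, which is linear in $v$. So $[E_i,W]=|\langle y_i,v\rangle|$ for some $y_i\in H$. Lemma~\ref{lower}, applied to lines in $H$, gives the bound $cN^{-\frac12-\frac3{2m}}$. \qed

\section{Discretization of Kubota's formula}

We now ask for one formula that is accurate for all convex bodies, flat or not. Let $e_N(n,k)$ be the infimum of all $\va$ for which there are $E_1,\dots,E_N\in G(n,k)$ and real $a_i$ with
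\[
\Bigl|V_k(K)-\sum_{i=1}^Na_i\vol_k(P_{E_i}K)\Bigr|\le\va V_k(K)\quad\text{for all convex bodies }K\subset\R^n.
\]

\begin{thm}\label{kubota}
If $q=n-k\le3$, then for $N\ge2$,
\[
e_N(n,k)\le CN^{-\frac12-\frac{4-q}{2m}}(\log N)^{(4-q)m+1},
\]
and this is achieved with nonnegative weights. For every $q$,
\[
e_N(n,k)\ge c\max\bigl\{N^{-\frac2q},\,N^{-\frac12-\frac3{2m}}\bigr\}.
\]
In particular, $e_N(n,k)=o(N^{-1/2})$ if and only if $n-k\le3$.
\end{thm}

The exponents agree when $q=1$, which is the known case, and when $k\le q\le3$. For $q\in\{2,3\}$ and $k>q$ we have not determined the exact exponent.

\subsection{Proof of Theorem \ref{kubota}}
We begin with a lemma on singular integrands. Fix $v\in\sph$, and take either
\[
r(A)=|P_{E_A}v|,\quad b=k,\qquad\text{or}\qquad r(A)=|P_{E_A^\perp}v|,\quad b=q.
\]
Put $\rho=M^{-1/b}$, so that $\rho\le1/\ld$.

\begin{lem}\label{sing}
Uniformly in $v$,
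\begin{equation}\label{tube}
\mu\{r\le s\}\le Cs^b\qquad(s\ge\rho).
\end{equation}
Let $-b/2<\alpha\le1$, and let $f$ be continuous on $\{|A|\le4\}$ and smooth where $r>0$, with
\[
|f|\le C(r+\rho)^\alpha,\qquad|\nabla^{n+1}f|\le Cr^{\alpha-n-1}.
\]
Then the $h_j(f)$ satisfy \eqref{bern} with $\va=CM^{-1/2}\ld^{-\alpha-b/2}$.
\end{lem}

\begin{proof}
Write $v=(x,y)$, and consider the first choice of $r$. For $|A|\le4$ we have $|x+Ay|=|T_AP_{E_A}v|\le C_2r(A)$. Let $\chi:\R^k\to[0,1]$ be continuous, compactly supported, and equal to one on the unit ball. The function $\chi((x+Ay)/(C_2s))$ belongs to $\JJ$ and majorizes the indicator of $\{r\le s\}$.

Its integral against $w$ is at most $Cs^k$. For $|y|\ge\frac14$ this follows from Fubini's theorem. For $|y|<\frac14$ we have $|x+Ay|\ge\frac12$ on the support of $w$, so the integral vanishes unless $s\ge c$. Since $\ld^{-10n}\le\rho^b$, \eqref{exact} gives \eqref{tube}. For the second choice of $r$, use $y-A^Tx$ in place of $x+Ay$.

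Put $\Phi=(r+\rho)^\alpha(1+\ld r)^{-n-1}$. For each $j$ there is $p_j\in\mathcal P$ with $|f-p_j|\le C\Phi$ on $B_j$. To see this, let $C_3$ be a large constant. If $r\le C_3/\ld$ throughout $B_j$, take $p_j=0$. Otherwise the Lipschitz function $r$ varies by at most a factor two on $B_j$, and a Taylor polynomial will do.

We have $h_j(f)=h_j(f-p_j)$. The Cauchy--Schwarz inequality and $\EE\nu_j=\mu_j$ give
\[
\EE h_j(f)^2\le\EE\Bigl(\int|f-p_j|\dd\nu_j\Bigr)^2\le\frac CM\int\Phi^2\dd\mu_j.
\]
Summing over $j$, and applying \eqref{tube} at the radii $s=2^i\rho$, $i\ge0$, we obtain
\[
\sum_j\EE h_j(f)^2\le\frac CM\sum_ss^{2\alpha+b}(1+\ld s)^{-2n-2}\le\frac CM\ld^{-2\alpha-b}.
\]
Finally, $|h_j(f)|\le CM^{-1}\max\{\ld^{-\alpha},\rho^\alpha\}$. This is at most $CM^{-1/2}\ld^{-\alpha-b/2}$, because $M^{-1/2}=\rho^{b/2}$, $\rho\le1/\ld$ and $\alpha+b/2>0$.
\end{proof}

\emph{The upper bound.} We take $b=q$ and $r=|P_{E^\perp}v|$. By continuity it suffices to treat smooth $K$ of positive curvature. We represent projection volumes by integrals over flags, in the spirit of \cite{GHHRW}.

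Let $\mathcal F$ be the compact manifold of pairs $(v,U)$, where $v\in\sph$ and $U\subset v^\perp$ is a subspace of dimension $q-1$. Diagonalize $\nabla^2h_K(v)$ on $v^\perp$. Up to a constant, the mixed discriminant in \eqref{disc} is then a sum over sets of $k$ eigenvectors. Each term is the product of their eigenvalues, times the determinant of $\nabla^2h_Q$ on the span of the other $q-1$ eigenvectors. So there is a positive measure $\theta_K$ on $\mathcal F$ such that
\[
V(K[k],Q[q])=\int_{\mathcal F}h_Q(v)\det\bigl(\nabla^2h_Q(v)|_U\bigr)\dd\theta_K
\]
for all smooth $Q$ of positive curvature. Taking $Q=B^n$ shows that $\theta_K(\mathcal F)\le CV_k(K)$.

For $0\le s\le1$, let $Q_s$ be the ellipsoid with support function $\langle Sv,v\rangle^{1/2}$, where $S=P_{E^\perp}+s^2I$. Put $F_s(E)=V(K[k],Q_s[q])$. By \eqref{mixed}, $F_0(E)$ is a constant multiple of $\vol_k(P_EK)$. For $s>0$, differentiating the support function gives $F_s=\int\Omega_s\dd\theta_K$, where
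\[
\Omega_s=h^{2-q}\det\bigl((S-zz^T)|_U\bigr)\ge0,\qquad h=(r^2+s^2)^{1/2},\qquad z=Sv/h.
\]
Where $r>0$, this formula also defines $\Omega_0$. Put $\Xi=\rho^2(r^2+\rho^2)^{-q/2}$. Since $P_{E_A^\perp}$ is smooth in $A$ and $|Sv|\le2h$, the chain rule gives
\begin{equation}\label{deriv}
|\nabla_A^i\Omega_\rho|+|\nabla_A^i\Xi|\le C(r+\rho)^{2-q-i},\qquad0\le i\le n+1,\quad|A|\le4.
\end{equation}
Both functions are $CM$-Lipschitz in $(v,U)$.

Monotonicity gives $F_0\le F_\rho$. Continuity and $\Omega_s\ge0$ give
\[
F_0=\lim_{s\to0}F_s\ge\int_{\{r\ge\rho\}}\Omega_0\dd\theta_K.
\]
Where $r<\rho$, we have $\Omega_\rho\le C\Xi$. Where $r\ge\rho$, changing $s$ from $0$ to $\rho$ changes each of $h/r$, $S$ and $z$ by $O(\rho^2/r^2)$, so $|\Omega_\rho-\Omega_0|\le C\Xi$. Consequently
\[
0\le F_\rho-F_0\le C\int\Xi\dd\theta_K.
\]
It follows that
\begin{equation}\label{reduce}
\Bigl|\int F_0(E_A)\dd(\nu-\mu)\Bigr|\le CV_k(K)\sup_{(v,U)}\Bigl(\Bigl|\int\Omega_\rho\dd(\nu-\mu)\Bigr|+\int\Xi\dd(\nu+\mu)\Bigr).
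\end{equation}
The supremum does not involve $K$.

Let $\va=M^{-1/2}\ld^{-(4-q)/2}$. Since $q\le3$, \eqref{deriv} allows us to apply Lemma~\ref{sing} with $\alpha=2-q$ to both $\Omega_\rho$ and $\Xi$. By Lemma~\ref{net}, there is a realization of $\nu$ for which both have integral $O(\va\log\ld)$ against $\nu-\mu$, uniformly in $(v,U)$. Moreover, \eqref{tube} gives $\int\Xi\dd\mu\le C\rho^2\log\ld$, and $\rho^2=M^{-1/2}\rho^{(4-q)/2}\le\va$.

So the right side of \eqref{reduce} is at most $CV_k(K)\va\log\ld$. By Theorem~\ref{john}(iii) and \eqref{exact}, replacing $\mu$ by $w\dd A$ costs only $C\ld^{-10n}V_k(K)$. The upper bound now follows from Kubota's formula, \eqref{charts}, and \eqref{convert} with $s=4-q$.

\emph{The lower bound.} Testing on $k$-dimensional unit cubes and using Theorem~\ref{crofton} gives the second term. For the first, let $K$ be the convex hull of the balls $B^n\cap E_i$. Then $K$ and $B^n$ have the same projection onto every $E_i$.

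Half of the sphere lies at distance at least $cN^{-1/q}$ from all the $E_i$. There $h_K(v)=\max_i|P_{E_i}v|\le1-cN^{-2/q}$. Hence
\[
\frac{V_k(K)}{V_k(B^n)}\le\Bigl(\frac{V_1(K)}{V_1(B^n)}\Bigr)^k\le1-cN^{-2/q}.
\]
A formula with relative error $\va$ forces $V_k(B^n)-V_k(K)\le2\va V_k(B^n)$. This completes the proof. \qed

\section{Discretization on the unit sphere $\sph$}

For $a_i\ge0$, the function $\sum_ia_i|P_{E_i}v|$ is the support function of a Minkowski sum of $k$-dimensional balls. The case $k=1$ is that of zonotopes.

\begin{thm}\label{balls}
For each $N\ge2$ there exist $E_1,\dots,E_N\in G(n,k)$ and $a_1,\dots,a_N\ge0$ such that
\[
\max_{v\in\sph}\Bigl|1-\sum_{i=1}^Na_i|P_{E_i}v|\Bigr|\le CN^{-\frac12-\frac{k+2}{2m}}(\log N)^{(k+2)m+1}.
\]
For every choice of $N$ subspaces and real weights, the left side is at least $cN^{-\frac12-\frac{k+2}{2m}}$.
\end{thm}

\begin{proof}
The lower bound is Lemma~\ref{lower}. The function $f_v(A)=|P_{E_A}v|$ satisfies the hypotheses of Lemma~\ref{sing} with $b=k$ and $\alpha=1$, and it is $1$-Lipschitz in $v$. By Lemma~\ref{net}, some realization of $\nu$ satisfies
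\[
\max_v\Bigl|\int f_v\dd(\nu-\mu)\Bigr|\le CM^{-\frac12}\ld^{-\frac{k+2}2}\log\ld.
\]
By \eqref{norm} and Theorem~\ref{john}(ii), $J^{-1}f_v$ is a uniformly bounded member of $\JJ$. So \eqref{exact} lets us replace $\mu$ by $w\dd A$. Add over the charts, divide by the constant $\int|P_Ev|\dd\sigma(E)$, and use \eqref{convert} with $s=k+2$.
\end{proof}

\section{Further examples}

\begin{exam}
Let $\Sigma\subset\R^n$ be a $k$-rectifiable set of finite measure. By the area formula,
\[
\int_E\#\bigl(\Sigma\cap(x+E^\perp)\bigr)\dd x=\int_\Sigma[E,T_y\Sigma]\dd\mathcal H^k(y).
\]
So the subspaces and weights of Theorem~\ref{crofton} recover $\mathcal H^k(\Sigma)$ from intersection counts with $N$ families of parallel flats. The relative error is $N^{-\frac12-\frac3{2m}}$ up to logarithms, simultaneously for all $\Sigma$. Flat sets show that this exponent is optimal.

For surfaces in $\R^4$ the exponent is $\frac54$, whereas $\beta=4$ gives $\frac78$. For three-dimensional sets in $\R^6$ it is $1$, whereas $\beta=9$ gives $\frac23$.
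\end{exam}

\begin{exam}
Fix $\delta>0$. For every $t\ge1$ there are $O_\delta(t^{m+\delta})$ great subspheres $E_i\cap\sph$ and weights $a_i\ge0$ such that
\[
\Bigl|\int_{\sph}Y\dd v-\sum_ia_iRY(E_i)\Bigr|\le C_\delta t^{-10n}\|Y\|_\infty
\]
for all spherical polynomials $Y$ of degree at most $t$.

Indeed, for large $t$ take $\ld=t^{1+\delta/(2m)}$, and use Theorem~\ref{john}(ii) and \eqref{exact}. By Bernstein's inequality for spherical polynomials, the derivatives of order $s$ of $A\mapsto RY(E_A)$ are $O_s(t^s\|Y\|_\infty)$. Use Theorem~\ref{local} to replace each $\mu_j$ by a formula that is exact for polynomials of degree less than $s$. This costs $O_s((t/\ld)^s\|Y\|_\infty)$, and we take $s\ge20mn/\delta$.

For $k=2$ and $n\ge4$ we obtain $t^{n-2+\delta}$ great circles. For even $n$, the Hopf fibration provides exact formulae with $O(t^{n-2})$ circles; compare \cite{Ku}. For odd $n$ there is no fibration by great circles, and the lattice of Lemma~\ref{lattice} takes its place.
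\end{exam}

We have not tried to minimize the powers of $\log N$. We do not know whether any logarithm is necessary in Theorems~\ref{crofton} and~\ref{balls} when $2\le k\le n-2$.

\begin{thebibliography}{99}

\bibitem{AB} S. Alesker and J. Bernstein, \emph{Range characterization of the cosine transform on higher Grassmannians}, Adv. Math. 184 (2004), 367--379.

\bibitem{BM} U. Betke and P. McMullen, \emph{Estimating the sizes of convex bodies from projections}, J. London Math. Soc. (2) 27 (1983), 525--538.

\bibitem{BL} J. Bourgain and J. Lindenstrauss, \emph{Distribution of points on spheres and approximation by zonotopes}, Israel J. Math. 64 (1988), 25--31.

\bibitem{BLM} J. Bourgain, J. Lindenstrauss and V. Milman, \emph{Approximation of zonoids by zonotopes}, Acta Math. 162 (1989), 73--141.

\bibitem{BEG} A. Breger, M. Ehler and M. Gr\"af, \emph{Quasi Monte Carlo integration and kernel-based function approximation on Grassmannians}, arXiv:1605.09165.

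\bibitem{BDN} M. D. Buhmann, F. Dai and Y. Niu, \emph{Discretization on high-dimensional domains}, arXiv preprint, November 2020.

\bibitem{Fr} K. K. Frolov, \emph{Upper error bounds for quadrature formulas on function classes}, Dokl. Akad. Nauk SSSR 231 (1976), 818--821.

\bibitem{GHHRW} P. Goodey, W. Hinderer, D. Hug, J. Rataj and W. Weil, \emph{A flag representation of projection functions}, Adv. Geom. 17 (2017), 303--322.

\bibitem{Gr} H. Groemer, \emph{Geometric Applications of Fourier Series and Spherical Harmonics}, Cambridge University Press, 1996.

\bibitem{Jo} F. John, \emph{The ultrahyperbolic differential equation with four independent variables}, Duke Math. J. 4 (1938), 300--322.

\bibitem{Ku} G. Kuperberg, \emph{Numerical cubature from Archimedes' hat-box theorem}, arXiv:math/0405366.

\bibitem{Ma} J. Matou\v sek, \emph{Improved upper bounds for approximation by zonotopes}, Acta Math. 177 (1996), 55--73.

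\bibitem{ORBV} F. Oggier, G. Rekaya, J.-C. Belfiore and E. Viterbo, \emph{Perfect space-time block codes}, IEEE Trans. Inform. Theory 52 (2006), 3885--3902.

\bibitem{Ro} L. Rodino, \emph{Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993.

\bibitem{Sc} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Si} J. W. Siegel, \emph{Optimal approximation of zonoids and uniform approximation by shallow neural networks}, arXiv:2307.15285.

\end{thebibliography}

\end{document}
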